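\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\advance\textwidth by 1.2in \advance\oddsidemargin by -.6in
\advance\evensidemargin by -.6in
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\bc}{\mathbf C}
\newcommand{\bz}{\mathbf Z}
\newcommand{\bp}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wH}{\widetilde H}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\chr}{\operatorname{char}}
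\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}
\title[The $n!/k$ conjecture and current algebras]{The $n!/k$ conjecture and a family of graded modules for current algebras in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_\mu$ be the Garsia--Haiman module of a partition $\mu$ of $n$, and let $\mu^1,\dots,\mu^k$ be distinct partitions of $n$ contained in one partition of $n+1$. We prove that the $M_{\mu^i}$ generate a distributive lattice and that their intersection has dimension $n!/k$, and we find the bigraded characters of all members of the lattice. This establishes the ``science fiction'' conjectures of Bergeron and Garsia. We then prove the conjecture of Bergeron, Bergeron, Garsia, Haiman and Tesler on diagrams with one hole. By Schur--Weyl duality the first result describes the common quotients of a family of graded modules for $\mathfrak{sl}_r\otimes\bc[x,y]$. Both results come from a decomposition of the Procesi bundle on linear subspaces of the Hilbert scheme of points in the plane.
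\end{abstract}
\maketitle

\section*{Introduction}

The motivation for this paper comes from the graded representation theory of current algebras. Chari and Greenstein \cite{CG} studied graded modules for $\mathfrak g\otimes\bc[t]/(t^2)$, which include many classical limits of Kirillov--Reshetikhin modules. Their method is to pass to the endomorphism ring of a projective generator and to compute with Koszul complexes. Much less is known when there are two variables. For $\mathfrak{sl}_r\otimes\bc[x,y]$, a basic family of graded modules is Schur--Weyl dual to the Garsia--Haiman modules $M_\mu$, and their characters are the Macdonald polynomials by Haiman's theorem \cite{H1}. The next question is how these modules are related for neighbouring partitions.

Bergeron and Garsia \cite{BG} proposed a complete answer. Take $k$ partitions of $n$, each obtained by removing a corner from the same partition. They predicted that the corresponding modules generate a distributive lattice, gave formulas for the characters, and conjectured that the intersection has dimension $n!/k$. In \cite{BBGHT} this circle of ideas led to a conjectural extension of the $n!$ theorem to diagrams with one hole, and the upper bound on the dimension was proved.

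The $n!/k$ conjecture was known for hook shapes \cite{A}. Kim, Lee and Oh \cite{KLO} evaluated the conjectural character at $q=t=1$ and found that it gives $n!/k$. Khoroshkin and Makedonskyi \cite{KM1,KM2} recently connected the problem with fusion products for current algebras, and treated $k=2$ for diagrams with two rows. To our knowledge the general case was open even for $k=2$.

We prove the conjectures of \cite{BG} just described for all partitions and all $k$, together with the conjecture of \cite{BBGHT} on diagrams with one hole. We also treat partitions obtained by adding a cell to a fixed partition. The fractions $1/k$ are then replaced by $1,\frac12,\frac5{12},\frac38,\dots$.

No result of \cite{CG} is needed, but the strategy is similar. The role of the projective generator is played by the Procesi bundle $P$ on the Hilbert scheme, and the answer is expressed through Koszul complexes. We use Haiman's theorems \cite{H1,H2} and a theorem of Boixeda Alvarez and Losev \cite{BL} on $P\otimes P$. The partitions $\mu^i$ are the torus fixed points of a projective space in the Hilbert scheme. We do not claim the idea of restricting $P$ to such spaces, which we associate with Haiman's work. The new step is an induction on the dimension of the projective space. It alternates Mumford's argument for regularity with a criterion, deduced from \cite{BL}, for a module of sections to be cyclic.

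Section~\ref{MR} contains the statements and an outline of the proof. In Section~\ref{PB} we collect the facts about $P$ that we need and prove the criterion. Section~\ref{LIN} describes $P$ on linear subspaces. The last two sections deal with intersections and with diagrams with one hole.

\section{Main results}\label{MR}

We work over $\bc$. A bigraded space is the same as a module for $T=(\bc^\times)^2$, and $\chr$ denotes its character, a function of $q$ and $t$. For a bigraded module $M$ over the symmetric group $\fS_n$, we write $\cF(M)$ for its bigraded Frobenius characteristic.

\subsection{}\label{MR10}
Let $S=\bc[x_1,y_1,\dots,x_n,y_n]$, where $x_i$ has weight $q$ and $y_i$ has weight $t$, with the diagonal action of $\fS_n$. Given a set $D\subset\bz_+^2$ of $n$ cells, put
$$\Delta_D=\det\big(x_i^ay_i^b\big)_{1\le i\le n,\ (a,b)\in D},$$
and let $M_D$ be the span of $\Delta_D$ and its partial derivatives of all orders.

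We identify a partition $\mu$ of $n$ with its diagram $\{(a,b):a<\mu_{b+1}\}$. Let $J_\mu\subset S$ be the ideal of all $f$ with $f(\partial)\Delta_\mu=0$, and set $R_\mu=S/J_\mu$. Then $M_\mu=J_\mu^\perp$ for the pairing $\langle f,g\rangle=(f(\partial)g)(0)$. By \cite{H1}, $M_\mu$ is the regular representation of $\fS_n$, and $\cF(M_\mu)=\cF(R_\mu)$ is the modified Macdonald polynomial $\wH_\mu$. Set $T_\mu=\prod_{(a,b)\in\mu}q^at^b$, and let $\nabla$ be the linear operator on symmetric functions with $\nabla\wH_\mu=T_\mu\wH_\mu$.

\subsection{}\label{MR20}
Let $\mu^1,\dots,\mu^k$ be distinct partitions of $n$ satisfying one of the following conditions:
\begin{enumerate}[(a)]
\item they are all contained in one partition $\lambda$ of $n+1$;
\item they all contain one partition $\kappa$ of $n-1$.
\end{enumerate}
The monomials $T_i=T_{\mu^i}$ are then distinct, and we set
$$\phi=\sum_{i=1}^k\wH_{\mu^i}\prod_{l\ne i}\frac{T_l}{T_l-T_i}.$$

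\begin{thm}\label{T1}
There exist bigraded $\fS_n$-submodules $N_K$ of $S$, indexed by the non-empty subsets $K$ of $\{1,\dots,k\}$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item We have $\sum_iM_{\mu^i}=\bigoplus_KN_K$ and $M_{\mu^i}=\bigoplus_{K\ni i}N_K$. In particular, the $M_{\mu^i}$ generate a distributive lattice.
\item We have $\cF(N_K)=\big(\prod_{i\notin K}T_i^{-1}\big)(-\nabla)^{k-|K|}\phi$. In particular, $\cF(M_{\mu^1}\cap\dots\cap M_{\mu^k})=\phi$.
\item Let $c=|K|$. In cases {\rm(a)} and {\rm(b)} respectively, the dimension of $N_K$ is
$$n!\,\frac{(c-1)!\,(k-c)!}{k!},\qquad\qquad(-1)^{c-1}\,n!\int_0^1\binom{s+k-1-c}{k-1}\,ds.$$
In particular, in case {\rm(a)},
$$\dim(M_{\mu^1}\cap\dots\cap M_{\mu^k})=\frac{n!}{k}.$$
\end{enumerate}
\end{thm}

\begin{rem}
It follows that $(-\nabla)^j\phi$ is Schur positive for $0\le j<k$. For $k=2$ this is Butler's conjecture. That special case needs only the splitting of $P$ on a line, which is immediate from \cite{H1}, and we claim no priority for it.
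\end{rem}

\subsection{}\label{MR30}
Let $\lambda$ be a partition of $n+1$ and let $c\in\lambda$ be any cell. The shadow of $c$ is the partition $\tau=\{d\in\bz_+^2:c+d\in\lambda\}$. If $d$ is a corner (a removable cell) of $\tau$, then $c+d$ is a corner of $\lambda$. Define $\gamma_{\tau,d}\in\mathbf Q(q,t)$ by Macdonald's Pieri rule
$$p_1^\perp\wH_\tau=\sum_d\gamma_{\tau,d}\,\wH_{\tau\setminus d},$$
where $d$ runs over the corners of $\tau$ and $p_1^\perp$ corresponds to restriction from $\fS_{|\tau|}$ to $\fS_{|\tau|-1}$. Our second result was conjectured in \cite{BBGHT}.

\begin{thm}\label{T2}
The module $M_{\lambda\setminus c}$ is a direct sum of $|\tau|$ copies of the regular representation of $\fS_n$, and
$$\cF(M_{\lambda\setminus c})=\sum_d\gamma_{\tau,d}\,\wH_{\lambda\setminus(c+d)}.$$
\end{thm}

\subsection{}\label{MR40}
We translate Theorem~\ref{T1} to current algebras. Let $V=\bc^r$ with $r\ge2$, and let $A=S\rtimes\fS_n$. For a bigraded $A$-module $M$, set $\cS(M)=(V^{\otimes n}\otimes M)^{\fS_n}$. An element $g\otimes f$ of $\mathfrak{sl}_r\otimes\bc[x,y]$ acts on $\cS(M)$ as $\sum_ig^{(i)}\otimes f(x_i,y_i)$. The character of $\cS(M)$ is $\cF(M)$ evaluated in $r$ variables. The module $W=\cS(S)$ is the global Weyl module of highest weight $n\omega_1$ \cite{FL}, and $W_\mu=W/\cS(J_\mu)$ is a bigraded quotient with character $\wH_\mu$.

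The functor $\cS$ is exact, so it preserves finite sums and intersections of submodules. Since $J_\mu=M_\mu^\perp$, we obtain the following.

\begin{cor}
Under the hypotheses of Theorem~\ref{T1}, the submodules $\cS(J_{\mu^i})$ of $W$ generate a distributive lattice. The largest common quotient $W/\sum_i\cS(J_{\mu^i})$ of the modules $W_{\mu^i}$ has character $\phi$.\hfill\qedsymbol
\end{cor}

\subsection{}\label{MR50}
As an example, take the three partitions of $5$ contained in $(3,2,1)$. The spaces $N_K$ have dimensions $40$, $20$, $40$ for $|K|=1,2,3$.

For case (b), take $\kappa=(2,1)$ and the partitions $(3,1)$, $(2,2)$, $(2,1,1)$. Then
$$\phi=s_4+(q+t)s_{31}+qt\,s_{211},$$
so the intersection has dimension $10=\frac5{12}\cdot4!$. The three spaces $N_K$ with $|K|=2$ have characters $q^2s_{22}$, $qt\,s_{22}$ and $t^2s_{22}$.

\subsection{}\label{MR60}
We now explain how the theorems are proved. Let $H_n$ be the Hilbert scheme of $n$ points in $\bc^2$. It carries the tautological bundle $B$ of rank $n$, the ample line bundle $\cO(1)=\det B$, and the Procesi bundle $P$. The latter is a quotient of $S\otimes\cO$ whose fibre at the monomial ideal $I_\mu$ is $R_\mu$. For a vector space $E$, let $\bp(E)$ be the space of lines in $E$, and let $Q=(E\otimes\cO)/\cO(-1)$.

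\begin{thm}\label{T3}
Let $\dim E=k$, and let $f:\bp(E)\to H_n$ be a morphism with $f^*\cO(1)\cong\cO(1)$.
\begin{enumerate}[{\rm(i)}]
\item The map $S\to H^0(\bp(E),f^*P)$ is surjective.
\item There are $\fS_n$-modules $\Phi_j$ and an $\fS_n$-equivariant isomorphism
$$f^*P\cong\bigoplus_{j=0}^{k-1}\Phi_j\otimes\bw^jQ.$$
If $E$ is a $T$-module and $f$ is $T$-equivariant, then the $\Phi_j$ are bigraded and the isomorphism can be chosen $T$-equivariant.
\end{enumerate}
\end{thm}

In both cases of \ref{MR20}, the ideals $I_{\mu^i}$ are the coordinate points of such a projective space. Theorem~\ref{T3} then reduces Theorem~\ref{T1}(i),(ii) to linear algebra in $\bw E$, and part (iii) is a Riemann--Roch computation. For Theorem~\ref{T2} we extend the decomposition to a neighbourhood of $\bp(E)$ in the nested Hilbert scheme. This expresses $R_\lambda$, as a module over $\bc[x_{n+1},y_{n+1}]$, through the Koszul homology of $I_\lambda$.

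\section{The Procesi bundle}\label{PB}

\subsection{}\label{PB10}
Let $\fm$ be the maximal homogeneous ideal of $S$. Let $Z_0\subset H_n$ be the reduced subvariety of ideals supported at the origin. We use the following theorems of Haiman, the first from \cite{H1} and the other two from \cite{H2}. The second also relies on \cite{BKR}.

\begin{enumerate}[(H1)]
\item The bundle $P$ is the direct image of the structure sheaf of the isospectral Hilbert scheme $X_n\subset H_n\times\bc^{2n}$. It is an $\fS_n\times T$-equivariant quotient algebra of $S\otimes\cO$, locally free of rank $n!$. We have $P^{\fS_n}=\cO$, the fibre at $I_\mu$ is $R_\mu$, and $P^*\cong P(-1)$ as vector bundles.
\item The endomorphism ring of $P$ is $A$. The functor $R\Hom(P,-)$ is an equivalence from the bounded derived category of coherent sheaves on $H_n$ to that of finitely generated right $A$-modules. Its inverse is $-\otimes^L_AP$.
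\item The map $S\to H^0(Z_0,P)$ is surjective, and $\dim H^0(Z_0,P)=(n+1)^{n-1}$.
\end{enumerate}

\subsection{}\label{PB20}
Let $\mathcal B=H^0(H_n,P\otimes P)$, regarded as an $A$-module through the first factor. Boixeda Alvarez and Losev \cite{BL} study the bundles $P^*\otimes\cO(d)\otimes P$ for arbitrary Weyl groups. For $\fS_n$ and $d=1$ this bundle is $P\otimes P$, and their results state that
\begin{equation}\label{BLeq}
H^i(H_n,P\otimes P)=0\quad(i>0),\qquad\qquad\dim\mathcal B/\fm\mathcal B=(n+1)^{n-1}.
\end{equation}
The following consequence, conjectured by Haiman, is also due to them. We include the short deduction.

\begin{lem}
The multiplication map $S\otimes S\to\mathcal B$ is surjective.
\end{lem}
\begin{proof}
The inclusion $Z_0\times\{0\}\subset X_n$ gives a homomorphism of algebras $P\to\cO_{Z_0}$ which kills $\fm P$. Applying it to the first factor, we get a map $\mathcal B/\fm\mathcal B\to H^0(Z_0,P)$. By (H3) this map is already surjective on the image of $1\otimes S$. By (H3) and \eqref{BLeq} its source and target have the same dimension. Hence $1\otimes S$ spans $\mathcal B/\fm\mathcal B$, and the graded Nakayama lemma applies.
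\end{proof}

\subsection{}\label{PB30}
The next proposition is the only place where \ref{PB20} is used.

\begin{prop}
Let $F$ be a coherent sheaf on $H_n$ such that $H^i(P(-1)\otimes F)=0$ for all $i>0$. Then the multiplication map $S\otimes H^0(F)\to H^0(P\otimes F)$ is surjective.
\end{prop}
\begin{proof}
Since $P(-1)\cong P^*$, the complex $R\Hom(P,F)$ is a module. The algebra $A$ is noetherian of finite global dimension, so this module has a finite resolution by finitely generated projectives. By (H2) we obtain an exact sequence
$$0\to F_s\to\dots\to F_1\to F_0\to F\to0$$
in which each $F_j$ is a direct summand of a finite direct sum of copies of $P$.

Tensor this sequence with $P$. By \eqref{BLeq} the bundles $P\otimes F_j$ have no higher cohomology. Therefore $H^0(P\otimes F_0)\to H^0(P\otimes F)$ is surjective. So $H^0(P\otimes F)$ is a quotient of a direct sum of copies of $\mathcal B$, with $A$ acting through the first factor throughout.

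By Lemma~\ref{PB20}, $\mathcal B$ is generated over $S$ by $\fS_n$-invariant elements. This property passes to direct sums and quotients. Finally, $H^0(P\otimes F)^{\fS_n}=H^0(F)$ by (H1).
\end{proof}

\subsection{}\label{PB40}
We also need the nested Hilbert scheme $H_{n,n+1}$ of pairs of ideals $I\supset I'$ of colengths $n$ and $n+1$. It is smooth and irreducible of dimension $2n+2$ \cite{Ch,ES}. Let $p$ and $g$ be its projections to $H_n$ and $H_{n+1}$. Let $\pi:H_{n,n+1}\to H_{n+1}\times\bc^2$ record $I'$ and the support of $I/I'$, and let $\cL$ be the line bundle $\ker(g^*B\to p^*B)$.

The image of $\pi$ is the universal family $Z$. Let $\cI$ be its ideal sheaf. We write $P_n$ for $P$ when the index matters.

\begin{enumerate}[(N1)]
\item Let $0\to\mathcal E_1\to\mathcal E_0\to\cI\to0$ be a locally free resolution over an open subset $U$ of $H_{n+1}\times\bc^2$. Then $\pi^{-1}(U)$ is the zero scheme in $\bp(\mathcal E_1)$ of the composite $\cO(-1)\to\mathcal E_1\to\mathcal E_0$. Its codimension is the rank of $\mathcal E_0$, and $\cO(-1)$ restricts to $\cL$. This is the identification of $H_{n,n+1}$ with the projectivized dualizing sheaf of $Z$ \cite{ES}.
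\item The complex $R\pi_*p^*P_n$ is the sheaf $P_{n+1}$, on which the coordinates of $\bc^2$ act as $x_{n+1},y_{n+1}$. This identification is $\fS_n\times T$-equivariant. It is the statement $Rg_*\cO_{X_{n,n+1}}=\cO_{X_{n+1}}$ proved in \cite[Section~3]{H1}, where $X_{n,n+1}=X_n\times_{H_n}H_{n,n+1}$.
\end{enumerate}

\section{Restriction to linear subspaces}\label{LIN}

In this section we prove Theorem~\ref{T3}. Write $\bp=\bp(E)$ and $\cG=f^*P$.

\subsection{}\label{LIN10}
A coherent sheaf $F$ on $\bp$ is $r$-regular if $H^i(F(r-i))=0$ for all $i>0$. In that case $H^i(F(j))=0$ whenever $i>0$ and $j\ge r-i$, and the map
$$H^0(F(r))\otimes H^0(\cO(j))\to H^0(F(r+j))$$
is surjective for $j\ge0$. The tensor product of an $r$-regular and an $r'$-regular vector bundle is $(r+r')$-regular. See \cite[Section~1.8]{La} for these facts.

\begin{prop}
The bundle $\cG$ is $0$-regular and the map $S\to H^0(\cG)$ is surjective.
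\end{prop}
\begin{proof}
We prove the two assertions together by induction on $k$. For $k=1$ they follow from (H1). Let $k\ge2$, choose a hyperplane $\bp'\subset\bp$, and put $\cG'=\cG|_{\bp'}$. Both assertions hold for $\cG'$. Consider the exact sequences
$$0\to\cG(j-1)\to\cG(j)\to\cG'(j)\to0.$$

The surjection $S\to H^0(\cG')$ factors through $H^0(\cG)$, so $H^0(\cG)\to H^0(\cG')$ is surjective. Since $\cG'$ is $0$-regular, it follows that $H^0(\cG(j))\to H^0(\cG'(j))$ is surjective for every $j\ge0$. Hence
$$H^1(\cG(j-1))\to H^1(\cG(j))\quad\text{is injective for }j\ge0.$$
If $i\ge2$, then $H^{i-1}(\cG'(j))=0$ for $j\ge1-i$. Hence
$$H^i(\cG(j-1))\to H^i(\cG(j))\quad\text{is injective for }j\ge1-i.$$
Serre's vanishing theorem now gives $H^i(\cG(j))=0$ for all $i\ge1$ and $j\ge-i$. Thus $\cG$ is $0$-regular.

In particular, $H^i(\cG(-1))=0$ for all $i>0$. The morphism $f$ is finite because $f^*\cO(1)$ is ample. So $F=f_*\cO_\bp$ satisfies the hypothesis of Proposition~\ref{PB30}. Since $H^0(F)=\bc$ and $H^0(P\otimes F)=H^0(\cG)$, the map $S\to H^0(\cG)$ is surjective.
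\end{proof}

\subsection{}\label{LIN20}
The following proposition completes the proof of Theorem~\ref{T3}.

\begin{prop}
There is a decomposition as in Theorem~\ref{T3}{\rm(ii)}, and
\begin{equation}\label{dimPhi}
\dim\Phi_{k-c}=(-1)^{c-1}\chi(\cG(-c)),\qquad1\le c\le k.
\end{equation}
\end{prop}
\begin{proof}
We may assume $k\ge2$. Let $1\le c\le k$. By regularity, $H^i(\cG(-c))=0$ if $i\ge c$. Since $\cG^*\cong\cG(-1)$, Serre duality gives
$$H^i(\cG(-c))^*\cong H^{k-1-i}(\cG(c-k-1)).$$
If $i\le c-2$, then $k-1-i>0$ and $c-k-1\ge-(k-1-i)$, so the right hand side vanishes by regularity. Thus $\cG(-c)$ has cohomology only in degree $c-1$.

Beilinson's spectral sequence \cite{Be} for $\cG(-1)$ has first page
$$E_1^{-a,i}=H^i(\cG(-1-a))\otimes\Omega^a(a),\qquad0\le a\le k-1,$$
and converges to $\cG(-1)$. We have shown that only the terms with $i=a$ can be non-zero. These all have total degree zero, so the sequence degenerates. Now $\Omega^a(a+1)\cong\bw^{k-1-a}Q$, up to a twist by $\det E$. Hence $\cG$ has a filtration with quotients $\Phi_j\otimes\bw^jQ$, where $\Phi_{k-c}$ is a twist of $H^{c-1}(\cG(-c))$. This gives \eqref{dimPhi}.

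There are no higher extensions between the bundles $\bw^jQ$ \cite{Be}, so the filtration splits. The spectral sequence is equivariant, and $\fS_n$ and $\fS_n\times T$ are reductive. Therefore the splitting can be chosen equivariant.
\end{proof}

\section{Intersections of Garsia--Haiman modules}\label{INT}

\subsection{}\label{INT10}
We first construct the morphism $f$ for the partitions of \ref{MR20}.

In case (a), let $E$ be the subspace of the socle of $\bc[x,y]/I_\lambda$ spanned by the monomials $e_i$ corresponding to the cells $\lambda\setminus\mu^i$. Set $f([e])=I_\lambda+\bc e$. There is an exact sequence
\begin{equation}\label{Ba}
0\to\cO(-1)\to(\bc[x,y]/I_\lambda)\otimes\cO\to f^*B\to0.
\end{equation}

In case (b), the cells $\mu^i\setminus\kappa$ give part of the monomial basis of $I_\kappa/(x,y)I_\kappa$. Let $e_i$ be the corresponding vectors of the dual basis and let $E$ be their span. Set $f([e])=\ker(e:I_\kappa\to\bc)$. There is an exact sequence
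\begin{equation}\label{Bb}
0\to\cO(1)\to f^*B\to(\bc[x,y]/I_\kappa)\otimes\cO\to0.
\end{equation}

In both cases $f$ is $T$-equivariant, $f^*\cO(1)\cong\cO(1)$, and $f([e_i])=I_{\mu^i}$. The weight of $e_i$ is $T_\lambda/T_i$ in case (a) and $T_\kappa/T_i$ in case (b). After twisting $E$ by a character we may assume that $e_i$ has weight $T_i^{-1}$.

\subsection{}\label{INT20}
We prove Theorem~\ref{T1}(i). Let $J$ be the kernel of $S\to H^0(\cG)$. For $0\le j<k$ we have $H^0(\bw^jQ)=\bw^jE$. Theorem~\ref{T3} therefore gives an isomorphism of bigraded $\fS_n$-modules
$$S/J\cong\bigoplus_{j=0}^{k-1}\Phi_j\otimes\bw^jE=\bigoplus_LC_L,\qquad C_L=\Phi_{|L|}\otimes\bigwedge_{i\in L}e_i,$$
where $L$ runs over the proper subsets of $\{1,\dots,k\}$.

The projection $S/J\to R_{\mu^i}$ is evaluation at $[e_i]$. On $\bw^jE$ this is the natural map to $\bw^j(E/\bc e_i)$. Hence
$$J_{\mu^i}/J=\bigoplus_{L\ni i}C_L.$$
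The pairing of \ref{MR10} identifies $J^\perp$ with the dual of $S/J$. Let $J^\perp=\bigoplus_KN_K$ be the dual decomposition, indexed so that $N_K$ is dual to $C_L$ for $L$ the complement of $K$. Then $M_{\mu^i}=J_{\mu^i}^\perp=\bigoplus_{K\ni i}N_K$, and (i) follows.

\subsection{}\label{INT30}
We prove Theorem~\ref{T1}(ii). Put $\phi_j=\cF(\Phi_j)$ and $z_i=T_i^{-1}$. Representations of $\fS_n$ are self-dual and the pairing respects bidegrees. So
$$\cF(N_K)=\phi_{k-|K|}\prod_{i\notin K}z_i,$$
and it remains to show that $\phi_j=(-\nabla)^j\phi$.

Let $\sigma_j^{(i)}$ be the $j$th elementary symmetric function of the $z_l$ with $l\ne i$. Taking the fibre of $\cG$ at $[e_i]$ gives
\begin{equation}\label{fibre}
\wH_{\mu^i}=\sum_{j=0}^{k-1}\phi_j\,\sigma_j^{(i)}.
\end{equation}
Lagrange interpolation of the polynomial $z^{k-1-j}$ at the points $z_1,\dots,z_k$ shows that
$$\sum_i\frac{z_i^{k-1-j}\,\sigma_{j'}^{(i)}}{\prod_{l\ne i}(z_i-z_l)}=(-1)^j\delta_{j,j'},\qquad0\le j,j'<k.$$
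Combining this with \eqref{fibre}, we get
$$\phi_j=\sum_i(-T_i)^j\,\wH_{\mu^i}\prod_{l\ne i}\frac{T_l}{T_l-T_i}=(-\nabla)^j\phi.$$

\subsection{}\label{INT40}
To find the dimensions we need the Chern character of $P$. In this subsection and the next we ignore all group actions.

\begin{lem}
In the rational Chow ring of $H_n$ we have $\ch(P)=n!\,\td(B^*)^{-1}$.
\end{lem}
\begin{proof}
This is clear for $n=1$, and we proceed by induction. Choose a resolution as in (N1) over all of $H_{n+1}\times\bc^2$. The sheaf $\cO_Z$ is resolved by the Koszul complex of two commuting endomorphisms of the pullback of $B$, so its class in $K$-theory is zero. Hence $[\mathcal E_0]-[\mathcal E_1]=1$. By (N1), the virtual tangent bundle of $g$ is
$$T_g=2+\big(\cL^{-1}[\mathcal E_1]-1\big)-\cL^{-1}[\mathcal E_0]=1-\cL^{-1}.$$
Since $[g^*B]=[p^*B]+[\cL]$, the induction hypothesis gives
$$\ch(p^*P_n)\td(T_g)=n!\,\td(p^*B^*)^{-1}\td(\cL^{-1})^{-1}=n!\,g^*\td(B^*)^{-1}.$$
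The morphism $g$ is projective and generically finite of degree $n+1$, and $Rg_*p^*P_n=P_{n+1}$ by (N2). The Grothendieck--Riemann--Roch theorem completes the induction.
\end{proof}

\subsection{}\label{INT50}
We prove Theorem~\ref{T1}(iii). Let $h$ be the hyperplane class of $\bp$ and let $\theta=h/(1-e^{-h})$. By Riemann--Roch, $\chi(\cG(u))$ is the coefficient of $h^{k-1}$ in $\ch(\cG)e^{uh}\theta^k$. Recall that the coefficient of $h^l$ in $e^{uh}\theta^{l+1}$ is the polynomial $\binom{u+l}{l}$.

In case (a), Lemma~\ref{INT40} and \eqref{Ba} give $\ch(\cG)=n!\,\theta$. Hence
$$\chi(\cG(u))=n!\,\frac{d}{du}\binom{u+k}{k}.$$
At $u=-c$ this equals $(-1)^{c-1}n!\,(c-1)!\,(k-c)!/k!$.

In case (b), Lemma~\ref{INT40} and \eqref{Bb} give $\ch(\cG)=n!\,(e^h-1)/h=n!\int_0^1e^{sh}\,ds$. Hence
$$\chi(\cG(u))=n!\int_0^1\binom{u+s+k-1}{k-1}\,ds.$$
Since $\dim N_K=\dim\Phi_{k-|K|}$, both formulas now follow from \eqref{dimPhi}. This completes the proof of Theorem~\ref{T1}.

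\section{Koszul homology and diagrams with one hole}\label{KOS}

\subsection{}\label{KOS10}
Let $\mathbf u$ be a finite sequence of monomials generating an ideal $I$ of finite colength in $\bc[x,y]$. Let $\mathbf H_j(\mathbf u)$ be the homology of the Koszul complex of $\mathbf u$, and set
$$h_{\mathbf u}(z)=\sum_j\chr\mathbf H_j(\mathbf u)\,z^j.$$
The module of syzygies of $\mathbf u$ is free. Let $\mathsf G$ be the multiset of weights of $\mathbf u$, and let $\mathsf S$ be the multiset of weights of a homogeneous basis of the syzygies. We identify a multiset of monomials in $q,t$ with its sum. Then
\begin{equation}\label{HB}
1-\mathsf G+\mathsf S=(1-q)(1-t)\chr(\bc[x,y]/I).
\end{equation}
For any such multiset $\mathsf X$, put $\Pi[\mathsf X]=\prod_{v\in\mathsf X}(1+vz)$.

\begin{lem}
We have $(1-q)(1-t)\,z\,h_{\mathbf u}(z)=(1+z)\Pi[\mathsf S]-\Pi[\mathsf G]$.
\end{lem}
\begin{proof}
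Let $F_0$ be the free module on $\mathbf u$ and let $F_1\subset F_0$ be the syzygies. The module of Koszul cycles in $\bw^jF_0$ is the kernel of a map of free modules, so it is reflexive. It contains $\bw^jF_1$, and the two agree away from the zero set of $I$, which has codimension at least two. Hence they are equal, and we have an exact sequence
\begin{equation}\label{res}
0\to\bw^{j+1}F_1\to\bw^{j+1}F_0\to\bw^jF_1\to\mathbf H_j(\mathbf u)\to0.
\end{equation}
The lemma follows on taking characters.
\end{proof}

When $\mathbf u$ is the minimal generating set of $I_\lambda$, we write $\mathbf H_j(\lambda)$, $h_\lambda$, $\mathsf G_\lambda$ and $\mathsf S_\lambda$. The elements of $\mathsf S_\lambda$ are the distinct monomials $s_d=q^{a+1}t^{b+1}$, where $d=(a,b)$ runs over the corners of $\lambda$.

\subsection{}\label{KOS20}
Let $\lambda$ be a partition of $n+1$ with $m$ corners, where $n\ge1$. Put $E_0=\Tor_0(I_\lambda,\bc)$ and $E=\Tor_1(I_\lambda,\bc)$. The space $E$ is the socle of $\bc[x,y]/I_\lambda$ with its weights multiplied by $qt$. So \ref{INT10} gives a morphism $f:\bp=\bp(E)\to H_n$.

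Let $\Phi_j$ be the modules of Theorem~\ref{T3} for this bigrading of $E$. They are all non-zero by \ref{INT50}. We let $\bc[x,y]$ act on $R_\lambda$ through $x_{n+1},y_{n+1}$.

\begin{prop}
There is an isomorphism
$$R_\lambda\cong\bigoplus_{j=0}^{m-1}\Phi_j\otimes\mathbf H_j(\lambda)$$
of bigraded modules over $\fS_n$ and $\bc[x,y]$. Moreover, $h_\lambda(z)|_{q=t=1}=|\lambda|(1+z)^{m-1}$.
\end{prop}
\begin{proof}
Let $o=(I_\lambda,0)\in H_{n+1}\times\bc^2$. On a $T$-stable affine neighbourhood $U$ of $o$, choose an equivariant resolution
$$0\to E\otimes\cO_U\to E_0\otimes\cO_U\to\cI\to0$$
whose first map vanishes at $o$. By (N1), $Y=\pi^{-1}(U)$ is a smooth subvariety of $U\times\bp$, and its scheme-theoretic fibre over $o$ is $\bp$. The restriction of $p$ to this fibre is $f$. We also write $Q$ for the pullback of $Q$ to $Y$.

\smallskip
{\em Step 1: the decomposition of $\cG=f^*P_n$ extends to a neighbourhood of $\bp$.}
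The conormal bundle $\mathcal N$ of $\bp$ in $Y$ fits into an exact sequence
$$0\to E_0^*\otimes\cO(-1)\to T_o^*U\otimes\cO\to\mathcal N\to0.$$
So $\mathcal N$ is $0$-regular, and so are its symmetric powers. Let $\mathcal K$ be the bundle of homomorphisms from $\bigoplus_j\Phi_j\otimes\bw^jQ$ to $p^*P_n$ on $Y$. Its restriction to $\bp$ is $\cG^*\otimes\cG\cong\cG\otimes\cG(-1)$, which is $1$-regular. Therefore
$$H^1(\bp,\mathcal K\otimes\operatorname{Sym}^l\mathcal N)=0\qquad\text{for all }l\ge0.$$
Let $\mathfrak a$ be the ideal sheaf of $\bp$ in $Y$. By the theorem on formal functions, $R^1\pi_*(\mathfrak a\mathcal K)$ vanishes near $o$. Hence every section of $\mathcal K|_\bp$ lifts to $Y$.

Lift the isomorphism of Theorem~\ref{T3} to an $\fS_n\times T$-invariant section. As $\pi$ is proper, the lift is an isomorphism after $U$ is replaced by a smaller $T$-stable neighbourhood. By (N2),
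\begin{equation}\label{split}
P_{n+1}|_U\cong\bigoplus_j\Phi_j\otimes\pi_*\bw^jQ.
\end{equation}

\smallskip
{\em Step 2: the sheaves $\pi_*\bw^jQ$ are Koszul homology.}
Let $\cH_j$ be the homology of the Koszul complex of $E_0\otimes\cO_U\to\cO_U$. It is supported on $Z$, which has codimension two. The argument for \eqref{res} shows that $\cH_j$ has a free resolution of length two. So it is Cohen--Macaulay of codimension two for $j<m$, and it vanishes for $j\ge m$ because $\cI$ has depth two and $\dim E_0=m+1$. The sheaf $\pi_*\bw^jQ$ is also Cohen--Macaulay of codimension two, since by \eqref{split} it is a summand of $P_{n+1}|_U$.

Let $U^\circ\subset U$ be the open set on which $E\otimes\cO\to E_0\otimes\cO$ has rank at least $m-1$. Over its complement the fibres of $\pi$ have positive dimension. Since $Y$ is irreducible and birational to $Z\cap U$, this complement has codimension at least two in $Z\cap U$.

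Over $U^\circ$ the map $\pi$ is an isomorphism onto $Z\cap U^\circ$, and $\cI$ is locally generated by at most two elements. So on $U^\circ$ the sheaf $\cH_1$ is the image of $E\otimes\cO_Z\to E_0\otimes\cO_Z$, which is $Q$, and $\cH_j=\bw^j\cH_1$. Both $\cH_j$ and $\pi_*\bw^jQ$ are the direct images of their restrictions to $U^\circ$, because they are Cohen--Macaulay. Hence they are equivariantly isomorphic on $U$.

\smallskip
{\em Step 3: restriction to $I_\lambda$.}
By \eqref{split} and Step 2, all the $\cH_j$ are flat over $H_{n+1}$. So Koszul homology commutes with restriction to $\{I_\lambda\}\times\bc^2$. This plane is contained in $U$, as $U$ is open and $T$-stable. Restricting \eqref{split} to it gives the isomorphism.

Finally, $Z$ has degree $n+1$ over $H_{n+1}$, and $\cH_j$ has generic rank $\binom{m-1}{j}$ on $Z$. Flatness gives $\dim\mathbf H_j(\lambda)=(n+1)\binom{m-1}{j}$.
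\end{proof}

\subsection{}\label{KOS30}
Fix $c=(a,b)\in\lambda$ with shadow $\tau$, and put $v=x^ay^b$ and $w=q^at^b$. Write $\mathsf S_\lambda=\mathsf O+w\mathsf S_\tau$, so that $\mathsf O$ corresponds to the corners of $\lambda$ outside the shadow. Set
$$\iota(z)=\sum_j\chr\big(v\,\mathbf H_j(\lambda)\big)z^j.$$

\begin{lem}
We have $\iota(z)=w\,\Pi[\mathsf O]\,h_\tau(wz)$.
\end{lem}
\begin{proof}
Let $\mathbf u$ be the minimal generating set of $I_\lambda$ with $v$ adjoined. The quotient of $\bc[x,y]$ by $(\mathbf u)$ has character $\chr(\bc[x,y]/I_\lambda)-w\chr(\bc[x,y]/I_\tau)$. By \eqref{HB}, the multisets attached to $\mathbf u$ are therefore
$$\mathsf G=\mathsf G_\lambda+w,\qquad\mathsf S=\mathsf O+w\mathsf G_\tau.$$
The module $\mathbf H_j(\mathbf u)$ is an extension of the kernel of $v$ on $\mathbf H_{j-1}(\lambda)$, shifted by $w$, by the cokernel of $v$ on $\mathbf H_j(\lambda)$. Hence
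$$h_{\mathbf u}(z)=(1+wz)h_\lambda(z)-(1+z)\iota(z).$$
Substitute Lemma~\ref{KOS10} for $h_{\mathbf u}$ and $h_\lambda$. The terms containing $\Pi[\mathsf G_\lambda]$ cancel, and we are left with
$$(1-q)(1-t)\,z\,\iota(z)=\Pi[\mathsf O]\Big((1+wz)\Pi[w\mathsf S_\tau]-\Pi[w\mathsf G_\tau]\Big).$$
By Lemma~\ref{KOS10} for $\tau$, the last factor is $(1-q)(1-t)\,wz\,h_\tau(wz)$.
\end{proof}

\subsection{}\label{KOS40}
We can now prove Theorem~\ref{T2}. Let $\ell_\lambda$ be the $\mathbf Q(q,t)$-linear map on polynomials in $z$ of degree less than $m$ which sends $z^j$ to $\cF(\Phi_j)$. Taking the fibres of $\cG$ at the coordinate points, as in \eqref{fibre}, we get
$$\ell_\lambda\big(\Pi[\mathsf S_\lambda-s_d]\big)=\wH_{\lambda\setminus d}$$
for every corner $d$ of $\lambda$. Proposition~\ref{KOS20} gives
$$\ell_\lambda(h_\lambda)=p_1^\perp\wH_\lambda,\qquad\ell_\lambda(\iota)=\cF(vR_\lambda).$$

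The polynomials $\Pi[\mathsf S_\tau-s_d]$ form a basis of the polynomials of degree less than $|\mathsf S_\tau|$. Expand $h_\tau$ in this basis and apply $\ell_\tau$. Since the $\wH_{\tau\setminus d}$ are linearly independent, we find that
$$h_\tau=\sum_d\gamma_{\tau,d}\,\Pi[\mathsf S_\tau-s_d].$$
(If $|\tau|=1$, both sides are $1$.) By Lemma~\ref{KOS30} we have $\iota=w\sum_d\gamma_{\tau,d}\,\Pi[\mathsf S_\lambda-s_{c+d}]$, and so
\begin{equation}\label{vR}
\cF(vR_\lambda)=w\sum_d\gamma_{\tau,d}\,\wH_{\lambda\setminus(c+d)}.
\end{equation}

Lemma~\ref{KOS30} and Proposition~\ref{KOS20} also show that $\iota|_{q=t=1}=|\tau|(1+z)^{m-1}$. As an ungraded $\fS_n$-module, $vR_\lambda$ is therefore a sum of $|\tau|$ copies of $\bigoplus_j\Phi_j\otimes\bc^{\binom{m-1}{j}}$. The latter is a fibre of $\cG$, so it is the regular representation.

It remains to compare $vR_\lambda$ with $M_{\lambda\setminus c}$. Put $\Delta'=\partial_{x_{n+1}}^a\partial_{y_{n+1}}^b\Delta_\lambda$. The annihilator of $v\in R_\lambda$ in the polynomial ring in $n+1$ pairs of variables is the annihilator of $\Delta'$ under differentiation. So the span of the derivatives of $\Delta'$ has Frobenius characteristic $w^{-1}\cF(vR_\lambda)$.

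The polynomial $\Delta_\lambda$ is invariant under simultaneous translation of all the points $(x_i,y_i)$, and so are all its derivatives. On translation invariant polynomials, the specialization $x_{n+1}=y_{n+1}=0$ is injective. Also, $\partial_{x_{n+1}}$ and $\partial_{y_{n+1}}$ act on them as $-\sum_{i\le n}\partial_{x_i}$ and $-\sum_{i\le n}\partial_{y_i}$. The specialization of $\Delta'$ is $\pm a!\,b!\,\Delta_{\lambda\setminus c}$. Hence specialization is an isomorphism of bigraded $\fS_n$-modules from the span of the derivatives of $\Delta'$ onto $M_{\lambda\setminus c}$. Together with \eqref{vR}, this proves Theorem~\ref{T2}.

\end{document}
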